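\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\let\epsilon\varepsilon
\let\phi\varphi
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hel}{\mathcal{H}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[2]{\par\vspace{3mm}\noindent\textbf{Step #1:} \textsl{#2}\par}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Weak limits of frozen-in fields remember only helicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{helicity, linking number, weak limits, coadjoint orbits, reconnection}
\subjclass[2020]{58D05, 76W05, 76B47}

\begin{abstract}
Arnold and Khesin asked whether an orbit of the group of volume preserving diffeomorphisms of a $3$-manifold can be dense in a level set of helicity. Negative answers are known in strong topologies. We show that the answer is positive as soon as the velocity is measured with less than one derivative.

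Let $\frac12<\alpha<1$ and let $B$ be an exact divergence-free field with finitely many zeros. Then the closure of its orbit, in the $C^\alpha$ norm of the velocity, consists of all fields with the helicity of $B$. For the group of all diffeomorphisms this holds for every $B\neq0$. Both statements fail in the $H^1$ norm of the velocity.
\end{abstract}

\maketitle

\section{Introduction}

The vorticity of an ideal fluid and the magnetic field of a perfectly conducting plasma are frozen in, i.e.\ they are carried along by the flow. In this paper we describe the fields that can be approached in this way from a given one.

Let $M$ be a closed connected oriented Riemannian $3$-manifold with volume form $\mu$. By a \emph{field} we mean a smooth exact $2$-form $B$, or equivalently the divergence-free vector field $X$ with $\iota_X\mu=B$. Its \emph{velocity} (or vector potential) $v_B$ is the unique coexact $1$-form with $dv_B=B$. We put
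$$
\Hel(B):=\int_M v_B\wedge B\qquad\text{and}\qquad \|B\|_\alpha:=\|v_B\|_{C^\alpha}.
$$
The \emph{orbit} $\Orb(B)$ consists of the fields $\phi^*B$, where $\phi$ is a diffeomorphism isotopic to the identity. Those with $\phi^*\mu=\mu$ form the \emph{coadjoint orbit} $\Orb_\mu(B)$. The \emph{helicity} $\Hel$ is constant on orbits, and it is the average linking number of the field lines, see Woltjer \cite{W}, Moffatt \cite{Mo} and Arnold \cite{A}.

A field has many other invariants, such as the knot types of its closed lines. Arnold and Khesin \cite[Section I.9]{AK} conjectured that helicity is nevertheless the only integral invariant. They also asked whether, in a suitable topology, coadjoint orbits are dense or at least somewhere dense in the level sets of $\Hel$. A similar expectation underlies Taylor's theory of plasma relaxation \cite{T}, where one assumes that helicity survives turbulence and that nothing else does. We refer to \cite{KMS} for the general background.

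Let us recall what is known. The conjecture on integral invariants was proved, under differentiability assumptions on the invariant, by Kudryavtseva \cite{K} and by Enciso, Peralta-Salas and Torres de Lizaur \cite{EPT} (see also \cite{KPY}). Faraco and Lindberg \cite{FL} proved that magnetic helicity is conserved in the ideal limit. The results on density point the other way. Khesin, Kuksin and Peralta-Salas \cite{KKP} found obstructions coming from KAM tori in high regularity. Cardona and Torres de Lizaur \cite{CT} found obstructions from contact topology in the $C^1$ norm of the velocity. Cardona, Chaidez and Torres de Lizaur \cite{CCT} answered the question negatively in the $C^1$ norm of the field. We are not aware of an earlier example of a dense orbit in a topology in which helicity is continuous.

Helicity is continuous with respect to $\|\cdot\|_\alpha$ for $\alpha>\frac12$. We show that for $\alpha<1$ it is the only constraint.

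\begin{theorem}\label{main}
Let $\frac12<\alpha<1$ and let $B\neq0$ be a field. A field $B'$ lies in the closure of $\Orb(B)$ with respect to $\|\cdot\|_\alpha$ if and only if $\Hel(B')=\Hel(B)$.
\end{theorem}

\begin{theorem}\label{volume}
Let $\frac12<\alpha<1$ and let $B$ be a field with finitely many zeros. A field $B'$ lies in the closure of $\Orb_\mu(B)$ with respect to $\|\cdot\|_\alpha$ if and only if $\Hel(B')=\Hel(B)$.
\end{theorem}

A generic field has finitely many zeros, so Theorem \ref{volume} answers the question of Arnold and Khesin positively in these topologies. It also gives uniqueness of helicity without any differentiability.

\begin{corollary}\label{casimir}
Let $\frac12<\alpha<1$. A function on the space of fields which is constant on coadjoint orbits and continuous with respect to $\|\cdot\|_\alpha$ is a function of helicity.
\end{corollary}

Another consequence is that the closure of the orbit contains the minimizers of the energy $\int|B|^2$ at fixed helicity. These are the relaxed states of Woltjer and Taylor.

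Density in $\|\cdot\|_\alpha$ for all $\alpha<1$ gives density in the $H^s$ norm of the velocity for all $s<1$. The next result shows that this range is sharp. We say that $B$ has a \emph{linked tube} if some solid torus is filled by closed field lines which link the whole field nontrivially, see Definition \ref{tube}.

\begin{theorem}\label{sharp}
Every level set of $\Hel$ contains fields with finitely many zeros which have a linked tube. Let $B$ have a linked tube.
\begin{enumerate}[\upshape(i)]
\item There is $c>0$ such that $\|v_{B'}\|_{L^2}\|B'\|_{L^2}\geq c$ for all $B'\in\Orb(B)$.
\item If a field $B'$ with finitely many zeros lies in the $L^2$-closure of $\Orb(B)$, then the closed lines of $B'$ fill a set of positive volume.
\item If $\Hel(B)\neq0$, then $\Orb(B)$ is nowhere dense in its level set with respect to the $L^2$ norm of the field.
\end{enumerate}
\end{theorem}

Part (i) is in the spirit of the energy bounds of Arnold \cite{A} and Freedman and He \cite{FH}. It shows that the approximating fields in Theorem \ref{main} cannot always have bounded energy. Let us note that the assumption $B\neq0$ is necessary, since $\Orb(0)=\{0\}$. We do not know whether Theorem \ref{volume} holds for every $B\neq0$. Our results are kinematic, and we do not claim that the approximating fields lie on one solution of the Euler or MHD equations.

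Let us explain the idea of the proofs. For Theorem \ref{sharp}(ii) it comes from Bouchala, Hencl and Zhu \cite{BHZ}, who build on Hencl and Mal\'y \cite{HM}. They show that a weak limit of Sobolev homeomorphisms with positive Jacobian cannot put two parts of a body in the same place. Otherwise one could select two unlinked curves, one in each part, on which the convergence is uniform and whose images are linked. We adapt this argument to field lines: typical lines converge uniformly, and their linking prevents them from collapsing.

For Theorem \ref{main} we use overlaps that create no linking. A loop which lies on a surface tangent to the field need not link any field line, even though it runs across many of them. We show that such loops really can be laid over the field in a weak limit. Where a loop is antiparallel to the field the two cancel, and the lines reconnect. Using this move we can add any ring whose linking with the total flux is zero. These rings then generate all changes that preserve helicity. The antiparallel reconnection is familiar from physics (see e.g.\ \cite{LRS}), and fine layers tangent to the field are used in the convex integration of ideal MHD in \cite{FLS}.

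\section{Preliminaries}

We fix $\alpha\in(\frac12,1)$, and $B_k\to B$ means $\|B_k-B\|_\alpha\to0$. All diffeomorphisms of $M$ are smooth and isotopic to the identity.

\begin{lemma}\label{basic}
\begin{enumerate}[\upshape(i)]
\item We have $\|dA\|_\alpha\leq C\|A\|_{C^\alpha}$ for every $1$-form $A$. In particular $B\mapsto\phi^*B$ is continuous for each diffeomorphism $\phi$.
\item If fields $B_k$ are bounded in $L^\infty$ and converge weakly to $B$, then $B_k\to B$.
\item If smooth maps $F_k\colon M\to M$ are uniformly Lipschitz and converge uniformly to the identity, then $F_k^*B\to B$.
\item Helicity is continuous.
\end{enumerate}
\end{lemma}

\begin{proof}
The Hodge projection is bounded on $C^\alpha$, which gives (i). The map $B\mapsto v_B$ is bounded from $L^q$ to $W^{1,q}$, and $W^{1,q}$ is compactly embedded into $C^\alpha$ for large $q$. This gives (ii). In (iii) the forms $F_k^*v_B$ converge weakly to $v_B$ and their differentials $F_k^*B$ are bounded, so (ii) applies. Finally (iv) follows from $|\int v\wedge dv'|\leq C\|v\|_{H^{1/2}}\|v'\|_{H^{1/2}}$.
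\end{proof}

\begin{definition}
We write $B\succ B'$ if the field $B'$ lies in the closure of $\Orb(B)$.
\end{definition}

By Lemma \ref{basic} this relation is transitive and it implies $\Hel(B')=\Hel(B)$. Clearly $B\succ B_k$ and $B_k\to B'$ imply $B\succ B'$. If a smooth map $F$ is a $C^1$-limit of diffeomorphisms, then $B\succ F^*B$. We use these facts without further comment.

A \emph{rectangle} is a product of two bounded open intervals, or its image under an orientation preserving diffeomorphism of $\R^2$. Let $J$ be a bounded open interval and let $Q$ be a rectangle. A \emph{box} is the image of $J\times Q$ under an orientation preserving embedding of a neighborhood of $\overline J\times\overline Q$ into $M$. We denote its coordinates by $(t,p)$ and we put $dp:=dp_1\wedge dp_2$. Every point where $B\neq0$ lies in a \emph{flow box}, i.e.\ a box in which $B=dp$.

We need the disc theorem (see \cite[Chapter 8]{H}). Consider two finite families of boxes with the same models in a connected open set $V$, each family having disjoint closures. Then a diffeomorphism supported in $V$ carries the first family to the second one and respects the coordinates. In particular, finitely many boxes with disjoint closures can be regarded as prescribed sub-boxes of one larger box.

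\begin{lemma}\label{twist}
Let $B=c\,dp$ in a box $J\times Q$, where $c>0$. Let $\beta\in C_c^\infty(Q)$ and $\chi\in C_c^\infty(J)$ with $\int\chi=0$. Then $B+\chi(t)\,dt\wedge d\beta\in\Orb(B)$.
\end{lemma}

\begin{proof}
Let $\psi_\tau$ be the flow of the vector field $Y$ given by $\iota_Ydp=d\beta$. It preserves $dp$ and $\beta$. Choose $\tau\in C_c^\infty(J)$ with $\tau'=\chi/c$ and put $G(t,p):=(t,\psi_{\tau(t)}(p))$. Then $G^*dp=dp+\tau'dt\wedge d\beta$.
\end{proof}

\subsection{Linking number and helicity}
Let $\gamma$ be a null-homologous closed curve. The circulation $\oint_\gamma v_B$ is the flux of $B$ through a surface bounded by $\gamma$. If $B$ consists of closed lines, it is the sum of their linking numbers with $\gamma$, weighted by flux. We therefore call it the \emph{linking of $\gamma$ with $B$}. By the Stokes theorem it is invariant, i.e.
\begin{equation}\label{invariance}
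\oint_{\phi^{-1}(\gamma)}v_{\phi^*B}=\oint_\gamma v_B .
\end{equation}

\begin{definition}\label{tube}
A \emph{linked tube} of $B$ is an embedded solid torus $T=\mathbb S^1\times Q$ in which $B=\rho(p)\,dp$ with $\rho>0$, such that the lines $\gamma_p:=\mathbb S^1\times\{p\}$ are null-homologous and $|\oint_{\gamma_p}v_B|\geq\lambda$ for some $\lambda>0$ and all $p\in Q$.
\end{definition}

For every $1$-form $A$ we have
\begin{equation}\label{polar}
\Hel(B+dA)=\Hel(B)+2\int A\wedge B+\int A\wedge dA .
\end{equation}
Suppose that $B(x)\neq0$. Then there is $A$, supported as close to $x$ as we wish, with $\int A\wedge B\neq0$. Hence if $B_k\to B$, there are numbers $s_k\to0$ such that $\Hel(B_k+s_k\,dA)=\Hel(B)$ for large $k$. We refer to this as \emph{correcting the helicity near $x$}.

\begin{lemma}\label{generic}
Let $K\neq M$ be a compact set, possibly empty, on which $B$ has no zeros, and let $B\neq0$. Then $B$ is a $C^\infty$-limit of fields $B+dA$ with $A=0$ on $K$ which have finitely many zeros and helicity $\Hel(B)$.
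\end{lemma}

\begin{proof}
An exact $2$-form supported near a given point can take any value there. By transversality, a generic small perturbation supported outside of $K$ has only nondegenerate zeros. We then correct the helicity near a point $x\notin K$ with $B(x)\neq0$. This creates no new zeros.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $f\in C_c^\infty(J\times Q)$. The lines of the field $dt\wedge df$ are the level curves of $f$ in the slices $\{t\}\times Q$. We want to know when these rings can be added to a given field. We first consider fields that do not depend on $t$.

\begin{definition}
Let $b$ be a smooth $2$-form on the closure of a rectangle $Q$. We denote by $\V(b)$ the set of all $\beta\in C_c^\infty(Q)$ with the following property. Whenever a field $B\neq0$ is equal to $b$ in some box $J\times Q$ and $\chi\in C_c^\infty(J)$, then
$$
B\succ B+\chi(t)\,dt\wedge d\beta .
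$$
\end{definition}

Note that the field on the right is again nonzero. Indeed, it agrees with $B$ outside of the box and it has the same restrictions to the slices. Also note that $\V(b|_{Q'})\subset\V(b)$ for every rectangle $Q'\subset Q$.

\begin{lemma}\label{slices}
\begin{enumerate}[\upshape(i)]
\item The set $\V(b)$ is a linear subspace of $C_c^\infty(Q)$, closed in the $C^1$ norm.
\item Let $B\neq0$, let $J\times Q$ be a box and let $b_t$ be the restriction of $B$ to $\{t\}\times Q$. If $f\in C_c^\infty(J\times Q)$ and $f(t,\cdot)\in\V(b_t)$ for all $t$, then $B\succ B+dt\wedge df$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Only additivity is not obvious. Let $\beta_1,\beta_2\in\V(b)$. Take smooth $1$-periodic functions $\theta_1,\theta_2$ with mean value $1$, supported in $(0,\frac12)+\mathbb Z$ and $(\frac12,1)+\mathbb Z$ respectively. Working in finitely many disjoint sub-boxes one after another, we obtain
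$$
B\succ B+\chi(t)\theta_1(kt)\,dt\wedge d\beta_1+\chi(t)\theta_2(kt)\,dt\wedge d\beta_2 .
$$
Now we let $k\to\infty$ and use Lemma \ref{basic}(ii).

(ii) For small $h>0$ consider the integers $j$ for which $jh$ is within distance $h$ of the projection of $\supp f$ to $J$. Put $J_j:=(jh-\frac h4,jh+\frac h4)$. Choose a smooth function $\kappa_h$ with $0\leq\kappa_h'\leq C$ and $|\kappa_h(t)-t|\leq h$, equal to $jh$ on $J_j$ and equal to $t$ near the ends of $J$. We enlarge $Q$ slightly, take a cutoff function $0\leq\zeta\leq1$ equal to $1$ on $Q$, and define
$$
F_h(t,p):=\bigl(t+\zeta(p)(\kappa_h(t)-t),\,p\bigr),
$$
extended by the identity. Replacing $\zeta$ by $\theta\zeta$ with $\theta<1$ gives a diffeomorphism, so $B\succ F_h^*B$. By Lemma \ref{basic}(iii) we have $F_h^*B\to B$, and thus $F_h^*B\neq0$ for small $h$. Moreover $F_h^*B=b_{jh}$ in $J_j\times Q$. Fix $\chi\in C_c^\infty(-\frac14,\frac14)$ with $\int\chi=1$. By our assumption
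$$
B\succ F_h^*B+\sum_j\chi\bigl(\tfrac th-j\bigr)\,dt\wedge d\bigl(f(jh,\cdot)\bigr).
$$
The sum is bounded and converges weakly to $dt\wedge df$ as $h\to0$.
\end{proof}

The next lemma creates rings in a region without any field. They are obtained by twisting a very weak flux many times.

\begin{lemma}\label{void}
We have $\V(0)=C_c^\infty(Q)$.
\end{lemma}

\begin{proof}
Let $B\neq0$ vanish in a box $W=J\times Q$. Let $\beta\in C_c^\infty(Q)$ and $\chi\in C_c^\infty(J)$.

\step{1}{The case $\int\chi=0$.}
Choose sub-boxes $W'\Subset W_1\Subset W$ such that $W'$ contains the support of $\chi(t)\beta(p)$. By the disc theorem there is another box, with coordinates $(t',p')$, whose axis $\{p'=0\}$ meets $W_1$ and such that $B=dp'$ near some point $x_0$ of the axis. Let $0\leq\zeta(t')\leq1$ be a cutoff function equal to $1$ on an open piece $K$ of the axis which contains $x_0$ and meets $W_1$. Let $\xi$ be a smooth nonincreasing function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $\delta>0$ and $s\in[0,1]$ we put
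$$
F_{\delta,s}(t',p'):=\Bigl(t',\,\bigl(1-(1-s)\zeta(t')\xi(|p'|/\delta)\bigr)p'\Bigr),
$$
extended by the identity. For $s>0$ this is a diffeomorphism. The maps $F_{\delta,0}$ are uniformly Lipschitz and converge to the identity as $\delta\to0$.

The map $F_{\delta,0}$ has rank one in the tube $K\times\{|p'|<\delta\}$, and for small $\delta$ it sends $W_1$ into $W$. Hence $F_{\delta,0}^*B$ vanishes on the union $V$ of this tube and $W_1$, which is open and connected. Take a small box $P\Subset V$ around $x_0$ which is a rescaled copy of $W'$ in the coordinates $(t',p')$. Let $R$ be the corresponding copy of $\chi\,dt\wedge d\beta$ in $P$. In $P$ we have $F_{\delta,s}^*B=s^2dp'$, so Lemma \ref{twist} gives $F_{\delta,s}^*B+R\in\Orb(B)$. Letting $s\to0$ we get $B\succ F_{\delta,0}^*B+R$. A diffeomorphism supported in $V$ which carries $W'$ to $P$ does not change $F_{\delta,0}^*B$. Therefore
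$$
B\succ F_{\delta,0}^*B+\chi\,dt\wedge d\beta,
$$
and we let $\delta\to0$.

\step{2}{Turning one ring over.}
Let $\beta$ be radial with respect to a point $q$ and supported in a square $Q_1\Subset Q$ centered at $q$. Let $J_1,J_2\Subset J$ have disjoint closures and let $\chi_i\in C_c^\infty(J_i)$ satisfy $\int\chi_1=\int\chi_2$. Let $t\mapsto c-t$ be the reflection of $J_2$ onto itself. By Step 1 we can add $(\chi_1(t)-\chi_2(c-t))\,dt\wedge d\beta$ to $B$.

Let $p\mapsto\bar p$ be a reflection of $Q_1$. There is a diffeomorphism supported in $W$ which is the identity on $J_1\times Q_1$ and is the half-turn $(t,p)\mapsto(c-t,\bar p)$ on $J_2\times Q_1$. Applying it we obtain
$$
B\succ B+(\chi_1+\chi_2)\,dt\wedge d\beta .
$$
Every $\chi\in C_c^\infty(J)$ is a bounded weak limit of finite sums of such functions $\chi_1+\chi_2$, where different pairs lie in disjoint intervals. Hence $\beta\in\V(0)$.

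By mollification and Riemann sums, radial functions with small supports span a $C^1$-dense subspace of $C_c^\infty(Q)$. We conclude by Lemma \ref{slices}(i).
\end{proof}

If $dt\wedge B=0$ in a box, then the slices are tangent to the field and $b_t=0$. Lemmas \ref{slices}(ii) and \ref{void} thus give the overlap announced in the Introduction:
\begin{equation}\label{overlap}
B\neq0,\quad dt\wedge B=0\ \text{ in }J\times Q,\quad f\in C_c^\infty(J\times Q)\qquad\Longrightarrow\qquad B\succ B+dt\wedge df .
\end{equation}
Since $f$ is arbitrary, we can also undo this move. We use it to reconnect the lines of a straight field.

\begin{lemma}\label{reconnect}
Let $B\neq0$ be equal to a $2$-form $b$ on $Q$ in a box $J\times Q$, and let $J'\Subset J_1\Subset J$ be intervals. Fix $\chi_1\in C_c^\infty(J)$ equal to $1$ on $J_1$ and $\chi_2\in C_c^\infty(J_1)$ equal to $1$ on $J'$. For a compactly supported $1$-form $\sigma=\sigma_1dp_1+\sigma_2dp_2$ on $Q$ put
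$$
B^\sigma:=B+d(\chi_1\sigma_1dp_1)+d(\chi_2\sigma_2dp_2).
$$
Then $B^\sigma\neq0$, $B^\sigma=b+d\sigma$ in $J'\times Q$, and $B\succ B^\sigma\succ B$.
\end{lemma}

\begin{proof}
Put $B_1:=B+d(\chi_1\sigma_1dp_1)$. The fields $B_1$ and $B^\sigma$ agree with $B$ outside of the box and near its two ends, so they are nonzero. In $J\times Q$ we have $dp_1\wedge B=dp_1\wedge B_1=0$. Using \eqref{overlap} with $p_1$ in the role of $t$ we get $B\succ B_1\succ B$. In $J_1\times Q$ we have $dp_2\wedge B_1=dp_2\wedge B^\sigma=0$, so in the same way $B_1\succ B^\sigma\succ B_1$.
\end{proof}

The integral $\int_Q\beta\,b$ is the total linking of the rings $dt\wedge d\beta$ with the straight field $b$, up to sign. We now show that it is the only obstruction.

\begin{lemma}\label{key}
If $\beta\in C_c^\infty(Q)$ and $\int_Q\beta\,b=0$, then $\beta\in\V(b)$.
\end{lemma}

\begin{proof}
By Lemma \ref{void} we may assume that $b\neq0$. Let $B$, $J$ and $\chi$ be as in the definition of $\V(b)$, and choose $J'\Subset J$ containing $\supp\chi$.

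\step{1}{Ropes of equal flux.}
Suppose that $b$ is supported in finitely many disjoint closed rectangles $R_u\subset Q$, that $\int_{R_u}b=\pm\epsilon$ for some $\epsilon>0$, and that both signs occur. We call these rectangles positive and negative ropes. Suppose also that $\beta$ is equal to a constant $c_u$ near each $R_u$.

Let $R_u$ be a positive rope and let $R_w$ be a negative one. Joining them by an arc and thickening, we find rectangles $U\Subset U'\Subset Q$ such that $U$ contains both ropes and $\overline{U'}$ meets no other rope. Take $\beta_{uw}\in C_c^\infty(U')$ equal to $1$ near $\overline U$. We claim that $\beta_{uw}\in\V(b)$.

Since $\int_Ub=0$, there is a $1$-form $\sigma$ with compact support in $U$ such that $b+d\sigma=0$ in $U$. We apply Lemma \ref{reconnect} in the box $J\times U$. The field $B^\sigma$ vanishes in $J'\times U'$, so by Lemma \ref{void} we can add $R:=\chi\,dt\wedge d\beta_{uw}$ to it. As $R=0$ in $J\times U$, Lemma \ref{reconnect} applies to $B+R$ as well, and
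$$
B\succ B^\sigma\succ B^\sigma+R=(B+R)^\sigma\succ B+R .
$$
This proves the claim.

The condition $\int\beta\,b=0$ says that the sum of $c_u$ over the positive ropes is equal to the sum over the negative ropes. Hence $\beta$ differs from a linear combination of the $\beta_{uw}$ by a function which vanishes near all ropes. This function is a finite sum of functions supported in rectangles where $b=0$. Lemmas \ref{void} and \ref{slices}(i) give $\beta\in\V(b)$.

\step{2}{Approximation by ropes.}
Now let $b$ and $\beta$ be general. We may assume that $Q$ is a product of intervals. Fix $\beta^0\in C_c^\infty(Q)$ with $\int\beta^0b\neq0$, and a product of intervals $Q'\Subset Q$ containing the supports of $\beta$ and $\beta^0$. We divide $Q'$ into $h^{-2}$ congruent cells.

For a cell $S$ put $n_S:=\lfloor h^{-3}\int_Sb\rfloor$. In the concentric cell of half the size we place $|n_S|+2$ disjoint congruent closed strips which fill a fixed portion of it. Let $b_S$ consist of one standard bump in each strip: $|n_S|$ bumps of flux $h^3\operatorname{sgn}n_S$, one of flux $h^3$ and one of flux $-h^3$. Then
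$$
|b_S|\leq Ch(|n_S|+2)\leq C\qquad\text{and}\qquad\Bigl|\int_S(b_S-b)\Bigr|\leq h^3 .
$$
Let $0\leq\zeta_h\leq1$ be equal to $1$ on $Q'$ and supported in its $h$-neighborhood. Fix a $2$-form $b^*$ with compact support in $Q\setminus\overline{Q'}$ and integral $1$. We define
$$
b_h:=(1-\zeta_h)b+\sum_Sb_S+a_hb^*,
$$
where $a_h=O(h)$ is chosen so that $\int_Q(b_h-b)=0$. The forms $b_h$ are bounded and converge weakly to $b$, and on $Q'$ they are as in Step 1. Bogovskii's right inverse of the divergence \cite{B} preserves smoothness and compact support, and it is bounded from $L^q$ to $W^{1,q}$ for $1<q<\infty$. It gives compactly supported smooth $1$-forms $\sigma_h$ with $d\sigma_h=b_h-b$ and $\sigma_h\to0$ in $C^\alpha$.

Let $E_h\colon Q'\to Q'$ be smooth, uniformly Lipschitz maps which converge to the identity and are constant near each of the half-size cells. (Use a staircase function in each coordinate.) Put
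$$
\beta_h:=\beta\circ E_h-a_h'\,\beta^0\circ E_h,
$$
where $a_h'$ is chosen so that $\int\beta_hb_h=0$. Then $a_h'\to0$, so $\beta_h$ are bounded in $C^1$ and converge uniformly to $\beta$. For small $h$ they have compact support in $Q'$. By Lemma \ref{reconnect}, and by Step 1 in the box $J'\times Q'$, we have
$$
B\succ B^{\sigma_h}\succ B^{\sigma_h}+\chi\,dt\wedge d\beta_h .
$$
By Lemma \ref{basic}(i),(ii) the last field converges to $B+\chi\,dt\wedge d\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We know that $B\succ B'$ implies $\Hel(B')=\Hel(B)$. Assume now that $B\neq0$ and $\Hel(B')=\Hel(B)$. We show that $B\succ B'$.

\step{1}{Making $B$ and $B'$ agree near one point.}
We may assume that $B'\neq0$, because $0$ is a limit of nonzero fields $dt\wedge df$, whose helicity vanishes. Choose points $x_0\neq x_1$ with $B(x_0)\neq0$ and $B'(x_1)\neq0$. Write $B'-B=dA$. After subtracting an exact form we have $A(x_0)=0$.

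Let $\xi_\epsilon$ be a cutoff function equal to $1$ near $x_0$, supported in the ball of radius $\epsilon$ around $x_0$, with $|d\xi_\epsilon|\leq C/\epsilon$. The fields $B+d((1-\xi_\epsilon)A)$ are bounded and converge to $B'$. We correct their helicity near $x_1$. It is enough to treat these approximating fields, so we may assume that
$$
B'=B+dA\qquad\text{and}\qquad A=0\text{ near }x_0 .
$$

\step{2}{Adding $dA$ piece by piece.}
Let $P=J\times Q_0$ be a flow box around $x_0$ whose closure misses $\supp A$. Fix $\beta_0\in C_c^\infty(Q_0)$ with $\int\beta_0\,dp=1$. A partition of unity gives
$$
dA=\sum_{i=1}^mdt_i\wedge df_i,
$$
where $f_i$ has compact support in a box $W_i$ with first coordinate $t_i$ and $\overline{W_i}\cap\overline P=\emptyset$. After a change of scale we can write $W_i=J\times Q_i$. We claim that there are $\Lambda_i\in C_c^\infty(J)$ such that
\begin{equation}\label{induction}
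B\succ B_i:=B+\sum_{j\leq i}dt_j\wedge df_j+\Lambda_i(t)\,dt\wedge d\beta_0,
\end{equation}
where the last term is supported in $P$.

This holds for $i=0$ with $\Lambda_0=0$. Suppose that it holds for $i-1$. The restriction of $B_{i-1}$ to each slice of $P$ is $dp$, and in particular $B_{i-1}\neq0$. By the disc theorem we regard $W_i$ and $P$ as sub-boxes of one box whose first coordinate $t$ extends both first coordinates. Put
$$
\lambda(t):=\int_{\{t\}\times Q_i}f_i\,B_{i-1}\qquad\text{and}\qquad f:=f_i-\lambda(t)\beta_0 .
$$
The integral of $fB_{i-1}$ over every slice of the large box is zero. Lemmas \ref{key} and \ref{slices}(ii) give $B_{i-1}\succ B_{i-1}+dt\wedge df$. This is \eqref{induction} with $\Lambda_i:=\Lambda_{i-1}-\lambda$.

\step{3}{Removing the rings from $P$.}
We have obtained
$$
B\succ B_m=B'+d(-\Lambda_m\beta_0\,dt).
$$
Since $B'=dp$ in $P$, formula \eqref{polar} gives $\Hel(B_m)=\Hel(B')-2\int\Lambda_m$. On the other hand $\Hel(B_m)=\Hel(B)=\Hel(B')$, and so $\int\Lambda_m=0$. By Lemma \ref{twist} the fields $B_m$ and $B'$ lie in the same orbit. Hence $B\succ B'$.
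\end{proof}

\section{Proof of Theorem \ref{volume}}

We show that the volume form can be changed while the field stays almost fixed. Let $B$ have a finite set $Z$ of zeros. For positive volume forms $\nu,\nu'$ we write $\nu\rightsquigarrow\nu'$ if there are diffeomorphisms $T_k$ with
$$
T_k^*\nu=\nu'\qquad\text{and}\qquad T_k^*B\to B .
$$
By Lemma \ref{basic}(i) this relation is transitive.

\begin{lemma}\label{density}
Consider a flow box with coordinates $(x,y,z)$ in which $B=dy\wedge dz$. For every compact subset $K$ of the box and every $L>0$ there is $\delta>0$ with the following property. Let $\nu=\rho\,dx\wedge dy\wedge dz$ in the box, with $\rho\geq1/L$ and $\|\rho\|_{C^1}\leq L$. Let $w$ be smooth and supported in $K$, with $\|w\|_{C^1}\leq\delta$. Then
$$
\nu\rightsquigarrow\nu+\partial w\;dx\wedge dy\wedge dz\qquad\text{for each }\partial\in\{\partial_x,\partial_y,\partial_z\}.
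$$
\end{lemma}

\begin{proof}
Let $r$ be the primitive of $\rho$ with respect to $x$ which vanishes at the beginning of the box. Then $(r,y,z)$ are coordinates and $\nu=dr\wedge dy\wedge dz$. For $\partial=\partial_x$ we use the diffeomorphism $(r,y,z)\mapsto(r+w,y,z)$, which preserves $B$. The substitution $(y,z)\mapsto(z,-y)$ exchanges the other two cases, so let $\partial=\partial_y$. Put $\rho':=\rho+\partial_yw$.

\step{1}{Oscillation inside of the surfaces $\{z=\mathrm{const}\}$.}
Let $\zeta$ be a cutoff function equal to $1$ near $K$. We define $T_k$ by
$$
(r,y,z)\circ T_k=\bigl(r+\sqrt2\,\epsilon\,\zeta x\cos kz,\ \ y+\sqrt2\,\epsilon^{-1}w\cos kz,\ \ z\bigr).
$$
We fix first $\epsilon$ and then $\delta$ so small, depending only on the box, $K$ and $L$, that on each surface $\{z=\mathrm{const}\}$ this is a $C^1$-small compactly supported perturbation of the identity. Then $T_k$ is a diffeomorphism. The fields
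\begin{equation}\label{osc}
T_k^*B=B-d\Bigl(\frac{\sqrt2}{\epsilon k}\sin(kz)\,dw\Bigr)
\end{equation}
are bounded. Furthermore $T_k^*\nu=m(x,y,z,kz)\,dx\wedge dy\wedge dz$, where $m$ is smooth, positive, $2\pi$-periodic in the last variable, and equal to $\rho$ outside of a compact set. The mean value of $m$ in the last variable is $\rho'$, because
$$
dr\wedge dy\wedge dz+d(\zeta x)\wedge dw\wedge dz=(\rho+\partial_yw)\,dx\wedge dy\wedge dz .
$$

\step{2}{Making the density exact.}
Let $z_0$ be the lower end of the range of $z$. Integration by parts shows that
\begin{equation}\label{average}
\int_{z_0}^s\bigl(m(x,y,z,kz)-\rho'(x,y,z)\bigr)\,dz=O(1/k),
\end{equation}
together with all derivatives in $x$ and $y$. Let $e_k(x,y)$ be this integral over the whole range of $z$. It has compact support and integral zero, and $e_k\to0$ in $C^\infty$. Fix a compactly supported function $\kappa(z)$ with integral $1$ and put $\rho_k:=\rho'+e_k\kappa$. We define $S_k(x,y,z):=(x,y,s_k(x,y,z))$ by
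$$
\int_{z_0}^{s_k}m(x,y,z',kz')\,dz'=\int_{z_0}^z\rho_k(x,y,z')\,dz' .
$$
For large $k$ this is a compactly supported diffeomorphism, and $S_k^*T_k^*\nu$ has density $\rho_k$. By \eqref{average} the maps $S_k$ are uniformly Lipschitz and converge to the identity. Moser's theorem \cite{M} gives diffeomorphisms $N_k$, converging to the identity in $C^\infty$, such that $(T_kS_kN_k)^*\nu$ has density $\rho'$ in the box and is equal to $\nu$ elsewhere.

We pull \eqref{osc} back by $S_kN_k$. The first term converges to $B$ by Lemma \ref{basic}(iii). The second term is bounded and it is the differential of a form of size $O(1/k)$. Hence $(T_kS_kN_k)^*B\to B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
By Theorem \ref{main} it is enough to show that the closure of $\Orb_\mu(B)$ contains $\phi^*B$ for every diffeomorphism $\phi$.

\step{1}{Volume forms which agree with $\mu$ near the zeros.}
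Let $\nu$ be a positive volume form with $\int\nu=\int\mu$ and $\nu=\mu$ near $Z$. We claim that $\mu\rightsquigarrow\nu$. Since $M\setminus Z$ is connected, $\nu-\mu$ is the differential of a $2$-form with compact support in $M\setminus Z$. A partition of unity gives $\nu-\mu=\sum_{i=1}^m\omega_i$, where each $\omega_i$ has the form $\partial w\;dx\wedge dy\wedge dz$ in some flow box.

We add the forms $\omega_1/N,\dots,\omega_m/N$ to $\mu$ one after another, and we repeat this $N$ times. All intermediate volume forms are within $O(1/N)$ in $C^1$ of the segment joining $\mu$ and $\nu$. For large $N$ every step is therefore covered by Lemma \ref{density}, and the claim follows.

\step{2}{The zeros.}
Let $\nu:=(\phi^{-1})^*\mu$. Near each point of $Z$ there is a local diffeomorphism which fixes this point and pulls $\nu$ back to $\mu$. (Integrate the density in one coordinate.) Its rescalings converge smoothly to a linear map with positive determinant. Hence there are diffeomorphisms $L_\epsilon$, supported in the $\epsilon$-neighborhood of $Z$ and bi-Lipschitz uniformly in $\epsilon$, such that $L_\epsilon^*\nu=\mu$ near $Z$.

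Step 1 gives $T_k$ with $T_k^*\mu=L_\epsilon^*\nu$ and $T_k^*B\to B$. The diffeomorphism $\Psi:=T_k\circ L_\epsilon^{-1}\circ\phi$ preserves $\mu$, and
$$
\Psi^*B=\phi^*(L_\epsilon^{-1})^*T_k^*B .
$$
We let $k\to\infty$ and then $\epsilon\to0$. By Lemma \ref{basic}(i),(iii) the limit is $\phi^*B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{casimir}]
Two linked tubes in a ball, with suitable fluxes, give a nonzero field of any prescribed helicity. By Lemma \ref{generic} each level set of $\Hel$ thus contains a field with finitely many zeros. By Theorem \ref{volume} its coadjoint orbit is dense in the level set, and so the function is constant there.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

\begin{proof}[Proof of Theorem \ref{sharp}]
\leavevmode
\step{1}{Existence of linked tubes.}
In a coordinate ball we place two disjoint tubes of closed field lines with nonzero fluxes. We arrange that two lines of the same tube are unlinked and that lines of different tubes have linking number one. The linking of a line of the first tube with the field is then the flux of the second tube. We prescribe the helicity by adding a field supported in another ball. Finally we apply Lemma \ref{generic}, where $K$ is a thinner closed tube inside of the first one. This changes neither the field in $K$ nor the circulations along its lines.

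\step{2}{Averaging over the lines and the proof of (i).}
Let $T$, $\gamma_p$ and $\lambda$ be as in Definition \ref{tube}, and let $\Phi:=\int_Q\rho\,dp$. Let $B_k=\phi_k^*B$, with vector field $X_k$ and velocity $v_k$. We parametrize the loops $\phi_k^{-1}(\gamma_p)$ with constant speed. Let $\eta_k$ be their distribution in $C(\mathbb S^1,M)$ with respect to the probability measure $\rho\,dp/\Phi$.

Let $G(x,\xi)$ be a continuous function on $TM$ which is a seminorm in $\xi$. The Fubini theorem in the tube gives
\begin{equation}\label{fubini}
\Phi\int\oint G(\gamma,\dot\gamma)\,d\eta_k(\gamma)=\int_{\phi_k^{-1}(T)}G(x,X_k)\,\mu\leq\int_MG(x,X_k)\,\mu .
\end{equation}
By \eqref{invariance} each of the loops satisfies $|\oint_\gamma v_k|\geq\lambda$. The choice $G=|v_k(\xi)|$ yields $\lambda\Phi\leq\|v_k\|_{L^2}\|B_k\|_{L^2}$, which is (i).

\step{3}{Uniform convergence of typical lines.}
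Suppose that $B_k$ converge in $L^2$ to a field $B'$ with finitely many zeros. We denote its vector field by $X'$ and its velocity by $v'$. Then $v_k$ converge to $v'$ in $L^2$. By \eqref{fubini} with $G=|\xi|$, the loops that are not $L$-Lipschitz have $\eta_k$-measure at most $C/L$. Hence a subsequence of $\eta_k$ converges weakly to a probability measure $\eta$ on Lipschitz loops.

For $\epsilon>0$ the length with respect to the norm $G+\epsilon|\xi|$ is lower semicontinuous under uniform convergence. We pass to the limit in \eqref{fubini} and let $\epsilon\to0$ to obtain
\begin{equation}\label{limit}
\Phi\int\oint G(\gamma,\dot\gamma)\,d\eta(\gamma)\leq\int_MG(x,X')\,\mu .
\end{equation}

The linking survives in the limit. Indeed, \eqref{fubini} with $G=|(v_k-v')(\xi)|$ shows that $\oint_\gamma(v_k-v')\to0$ in $\eta_k$-mean. The set of $L$-Lipschitz loops with $|\oint_\gamma v'|\geq\lambda/2$ is closed, and its $\eta_k$-measure is at least $1-C/L-o(1)$. Therefore
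\begin{equation}\label{survives}
\Bigl|\oint_\gamma v'\Bigr|\geq\frac\lambda2\qquad\text{for $\eta$-a.e.\ }\gamma .
\end{equation}
In particular almost no limit loop is constant.

\step{4}{The proof of (ii).}
By \eqref{limit} with $G=g(x)|\xi|$, the mean length of the part of $\gamma$ in a Borel set $E$ is at most $\Phi^{-1}\int_E|X'|\,\mu$. For a ball of radius $r$ this is $O(r^3)$. A nonconstant loop through the center has length at least $r$ in the ball when $r$ is small. By Fatou's lemma almost every loop thus avoids the zeros of $X'$.

The choice $G=|X'(x)\times\xi|$ shows that almost every loop is tangent to $X'$, and hence it lies in a single field line. If this line were not closed, the loop would lift to a closed path in $\R$ and we would have $\oint_\gamma v'=0$. This contradicts \eqref{survives}. So the union $E$ of the closed lines of $B'$ carries a positive mean length, and therefore $\mu(E)>0$.

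\step{5}{The proof of (iii).}
By Robinson's version of the Kupka--Smale theorem \cite{R}, a $C^\infty$-generic divergence-free vector field has only nondegenerate zeros and nondegenerate closed orbits. The perturbations in the proof are supported in small balls, so the same holds among exact fields. Such a field has finitely many zeros and countably many closed lines, and this is not affected by multiplication by a nonzero constant. As $\Hel(B)\neq0$, rescaling shows that these fields are dense in the level set of $B$. By (ii) none of them lies in the $L^2$-closure of $\Orb(B)$.
\end{proof}

\end{document}
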